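\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\kar}{char}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Symd}{Symd}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\s}{\sigma}
\newcommand{\vf}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tp}{\mathsf{t}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Isotropy and generic splitting of quadratic pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

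\begin{abstract}
We show that a quadratic pair on a central simple algebra becomes isotropic under generic splitting if and only if it becomes isotropic over an extension of odd degree, and that generic splitting never makes a non-hyperbolic quadratic pair hyperbolic. It follows that totally decomposable quadratic pairs of any index are anisotropic or hyperbolic. Analogous results hold for symplectic and unitary involutions and for generalised quadratic forms, singular ones included. This settles the case of characteristic two of theorems of Karpenko, Tignol and Zhykhovich. The proof is elementary and works in every characteristic. It reads off the Witt index after generic splitting from a single quadratic form over a rational function field.

\medskip\noindent
\emph{Mathematics Subject Classification (MSC 2020):} 11E39, 11E81, 16W10, 16K20.
\end{abstract}

\maketitle

\section{Introduction}

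A basic way to study an algebra with orthogonal involution is to split the algebra and then to apply quadratic form theory. The quadratic pairs of \cite[\S5]{KMRT} make this possible in every characteristic. The method requires control over the information that is lost by splitting, and totally decomposable quadratic pairs are a typical instance. Over any splitting field, such a pair is adjoint to a Pfister form. This was proved by Becher \cite{Becher} in characteristic different from two and by Becher and Dolphin \cite{BD} in characteristic two. One would like to conclude, as proposed in \cite{BPQ}, that the pair shares with Pfister forms the property that isotropy implies hyperbolicity. For this one needs a splitting field over which a given non-hyperbolic pair stays non-hyperbolic.

In characteristic different from two, this problem has been solved. After the case of index two had been treated in \cite{Dejaiffe} and \cite{PSS}, Karpenko proved that a non-hyperbolic orthogonal involution stays non-hyperbolic over the function field of the Severi--Brauer variety \cite{Khyp}. He then showed that an orthogonal involution which is isotropic over this field is isotropic over an odd degree extension of the base field \cite{Kiso}. Symplectic involutions were treated by Tignol in appendices to these two articles (see also \cite{BDQ}), and unitary involutions by Karpenko and Zhykhovich \cite{KZ}. These proofs rest on motivic decompositions of projective homogeneous varieties and on Steenrod operations.

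Much less is known in characteristic two. Karpenko showed in any characteristic that the Witt index of a generically split quadratic pair is divisible by the index of the algebra \cite{Kpair}. Becher and Dolphin proved non-hyperbolic splitting for algebras of index two \cite{BDhyp}, and anisotropy is also known to be preserved in that case (see \cite{Nok}). Steenrod operations have since been constructed in characteristic two \cite{Primozic}, but to our knowledge neither the hyperbolicity theorem nor the isotropy theorem has been established there for general index.

In this article we prove both theorems over arbitrary fields. Let $\cA=(A,\s,f)$ be an algebra with quadratic pair over a field $F$, and let $X$ be the Severi--Brauer variety of $A$. Each $\s$-symmetric element $s$ defines a quadratic form $x\mapsto f(xs\s(x))$ on $A$. Let $\tau$ be the form obtained when $s$ is the generic symmetric element; it is defined over a rational function field over $F$. Our main result is the following equality of Witt indices:
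$$\max_{[L:F]\text{ odd}} i(\cA_L)\;=\;i(\cA_{F(X)})\;=\;\frac{i_W(\tau)}{\deg(A)}\,.$$
In particular, $\cA$ is hyperbolic if it is hyperbolic over $F(X)$. We prove this together with the versions for symplectic and unitary involutions (Corollary~\ref{cor:main}), as a special case of results on generalised quadratic forms (Theorems~\ref{thm:witt} and~\ref{thm:hyp}). The results on isotropy also cover singular forms. As a consequence, totally decomposable quadratic pairs, symplectic involutions and unitary involutions are anisotropic or hyperbolic, whatever the index and the characteristic (Theorem~\ref{thm:totdec}).

Our approach uses neither motives nor cohomological operations, and the description by means of $\tau$ appears to be new in every characteristic. Isotropy of $\cA$ means that a certain linear system of quadratic forms has a common zero, and $\tau$ is the generic member of this system. Colliot-Th\'el\`ene and Levine \cite{CTL} showed that isotropy of the generic member of any system yields a common zero of odd degree. Our observation is that, for the system at hand, the generic member is a transfer from splitting fields of $A$, namely from those generated by eigenvalues. Hence it is isotropic as soon as $\cA$ is isotropic over all splitting fields.

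We do not prove the stronger conjecture that an anisotropic quadratic pair stays anisotropic over $F(X)$ (see \cite{Kpair}). Our result shows that, in every characteristic, this is equivalent to the analogue of Springer's theorem for quadratic pairs, for which we refer to \cite{BQ} and \cite{Nok}. For unitary involutions the odd degree extension cannot be omitted in general, by an example in \cite{PSS}.

\section{Quadratic forms over fields}

In this section we collect the facts on quadratic forms that we need. Our reference for these is \cite{EKM}. Throughout, $F$ is an arbitrary field and vector spaces are finite-dimensional. Scalar extension to a field $K$ is indicated by a subscript $K$. The trivial extension counts as an extension of odd degree.

Let $q$ be a quadratic form on an $F$-vector space $V$, with polar form $b_q(x,y)=q(x+y)-q(x)-q(y)$. We do not assume $b_q$ to be nondegenerate; if it is, then $q$ is called \emph{nonsingular}. A subspace $U\subseteq V$ is \emph{totally isotropic} if $q|_U=0$. In this case $U$ is contained in its orthogonal space $U^\perp$, and $q$ induces a quadratic form on $U^\perp/U$. The largest dimension of a totally isotropic subspace is denoted by $i_W(q)$.

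\begin{lemma}\label{lem:enlarge}
Let $U$ and $U'$ be totally isotropic subspaces with $\dim(U')>\dim(U)$. Then $U'\cap U^\perp\not\subseteq U$. In particular, $i_W(q)=\dim(U)$ if and only if the form induced on $U^\perp/U$ is anisotropic.
\end{lemma}
\begin{proof}
The polar form gives a linear map from $U'$ to the dual of $U/(U\cap U')$, with kernel $U'\cap U^\perp$. Hence
$$\dim(U'\cap U^\perp)\geq \dim(U')-\dim(U)+\dim(U\cap U')>\dim(U\cap U')\,.$$
This proves the first statement. The second follows, since an isotropic vector of $U^\perp/U$ can be used to enlarge $U$.
\end{proof}

\begin{prop}\label{prop:springer}
If $K/F$ is of odd degree or purely transcendental, then $i_W(q_K)=i_W(q)$.
\end{prop}
\begin{proof}
For anisotropic $q$, see \cite[(18.5) and (7.15)]{EKM}. The general case follows by Lemma~\ref{lem:enlarge}.
\end{proof}

By a \emph{common zero over $K$} of a family of quadratic forms on $V$ we mean a nonzero vector of $V_K$ at which all of them vanish. The next two statements are due to Colliot-Th\'el\`ene and Levine \cite{CTL}, who treat forms of any degree. As they are essential for us, we give direct proofs.

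\begin{lemma}\label{lem:curve}
Let $q,q',q_1,\dots,q_r$ be quadratic forms on $V$, where $r\geq 0$, and let $t$ be an indeterminate. Assume that $q+tq',q_1,\dots,q_r$ have a common zero over an odd degree extension of $F(t)$. Then $q,q',q_1,\dots,q_r$ have a common zero over an odd degree extension of $F$.
\end{lemma}
\begin{proof}
Let $K/F(t)$ be the extension and let $x\in V_K$ be the common zero. In the following, $v$ runs over the normalised discrete valuations of $K$ that are trivial on $F$. We write $F(v)$ for the residue field and set $\deg(v)=[F(v):F]$. By \cite[(1.4.11)]{Stichtenoth} we have
\begin{equation}\label{eq:degree}
\sum_v v(c)\deg(v)=0\ \text{ for } c\in K^\times,\qquad \sum_v\min\{0,v(t)\}\deg(v)=-[K:F(t)]\,.
\end{equation}
Fix an $F$-basis of $V$ and let $v(x)$ be the least value of $v$ on the coordinates of $x$. Then $v(x)=0$ for almost all $v$. For a uniformiser $\pi$ of $v$, the vector $\pi^{-v(x)}x$ has a nonzero residue $x_v\in V_{F(v)}$. The forms $q_1,\dots,q_r$ vanish at $x_v$.

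Set $c=q'(x)$, so that $q(x)=-tc$. If $c=0$, then every $x_v$ is a common zero of all the forms, and by \eqref{eq:degree} there is some $v$ of odd degree. Assume that $c\neq 0$ and set
$$n_v=\min\bigl\{v(q(\pi^{-v(x)}x)),\,v(q'(\pi^{-v(x)}x))\bigr\}=v(c)+\min\{0,v(t)\}-2v(x)\,.$$
The first expression shows that $n_v\geq 0$. By the second and \eqref{eq:degree}, the integer $\sum_v n_v\deg(v)$ is odd. Hence there is some $v$ for which both $n_v$ and $\deg(v)$ are odd. Then $n_v>0$, and so $q(x_v)=q'(x_v)=0$.
\end{proof}

\begin{prop}\label{prop:CTL}
Let $q_1,\dots,q_m$ be quadratic forms on $V$, where $m\geq 1$. If $t_1q_1+\dots+t_mq_m$ is isotropic over the rational function field $F(t_1,\dots,t_m)$, then $q_1,\dots,q_m$ have a common zero over an odd degree extension of $F$.
\end{prop}
\begin{proof}
The field $F(t_1,\dots,t_m)$ is purely transcendental over $F(t_2/t_1,\dots,t_m/t_1)$. Dividing by $t_1$, applying Proposition~\ref{prop:springer} and renaming the variables, we obtain the case $j=1$ of the following statement: the forms
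$$q_1+t_{j+1}q_{j+1}+\dots+t_mq_m,\quad q_2,\quad\dots,\quad q_j$$
have a common zero over an odd degree extension of $F(t_{j+1},\dots,t_m)$. For $j<m$, Lemma~\ref{lem:curve} over the field $F(t_{j+2},\dots,t_m)$, with $t=t_{j+1}$ and $q'=q_{j+1}$, leads from $j$ to $j+1$. The case $j=m$ is the assertion.
\end{proof}

\section{Algebras with involution}\label{sec:alg}

We follow \cite[\S2]{KMRT} for the terminology on involutions. Let $(A,\s)$ be a central simple $F$-algebra with involution of either kind, of degree $n$ and with centre $Z$. Thus either $Z=F$, or $Z$ is a quadratic \'etale $F$-algebra on which $\s$ acts nontrivially, in which case $\s$ is \emph{unitary}. The case $Z\simeq F\times F$ is allowed, so that scalars can be extended to any field. In all cases $A$ is semisimple. We write
$$\Sym(A,\s)=\{a\in A\mid \s(a)=a\},\qquad \Symd(A,\s)=\{a+\s(a)\mid a\in A\}\,,$$
and $\Alt(A,\s)=\{a-\s(a)\mid a\in A\}$. Let $T=\Tr_{Z/F}\circ\Trd_A\colon A\to F$. Then $T\circ\s=T$, and $(a,b)\mapsto T(ab)$ is a nondegenerate symmetric bilinear form on $A$.

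We fix one of the following three \emph{settings}. Each comes with a subspace $S\subseteq\Sym(A,\s)$ and an integer $\eps$.
\begin{enumerate}
\item[(O)] $Z=F$, and $\s$ is orthogonal if $\kar(F)\neq 2$. Here $S=\Sym(A,\s)$ and $\eps=1$.
\item[(S)] $Z=F$ and $\s$ is symplectic. Here $S=\Symd(A,\s)$ and $\eps=2$.
\item[(U)] $\s$ is unitary. Here $S=\Sym(A,\s)=\Symd(A,\s)$ and $\eps=1$.
\end{enumerate}
In characteristic two, a symplectic involution occurs in both (O) and (S), and the choice of setting is part of the data. We have $aS\s(a)\subseteq S$ for all $a\in A$, and the formation of $S$ commutes with scalar extension.

Suppose for a moment that $F$ is algebraically closed. In settings (O) and (S) we may write $A=M_n(F)$ and $\s(a)=ga^\tp g^{-1}$, where $g$ is symmetric in (O) and alternating in (S). Then $S$ consists of the matrices $cg^{-1}$ with $c$ symmetric in (O) and $c$ alternating in (S), and $a(cg^{-1})\s(a)=(aca^\tp)g^{-1}$. In setting (U) we may write $A=M_n(F)\times M_n(F)$ and $\s(a_1,a_2)=(a_2^\tp,a_1^\tp)$. Then $S$ consists of the pairs $(c,c^\tp)$, and $s\mapsto as\s(a)$ corresponds to $c\mapsto a_1ca_2^\tp$.

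Returning to an arbitrary field, we call an idempotent $e\in A$ \emph{basic} if, over an algebraic closure of $F$, it has rank $\eps$ in each matrix factor.

\begin{lemma}\label{lem:basic}
If $e\in A$ is a basic idempotent, then $AeA=A$ and $\dim_F(eS\s(e))=1$.
\end{lemma}
\begin{proof}
We may assume that $F$ is algebraically closed. The first claim is then clear. Write $e=pe_0p^{-1}$ with $p\in A^\times$ and $e_0$ diagonal. Then $eS\s(e)=p\,(e_0S\s(e_0))\,\s(p)$. By the description above, $e_0S\s(e_0)$ is identified with the space of $1\times 1$ matrices in (O) and (U), and with the space of alternating $2\times 2$ matrices in (S).
\end{proof}

We call a field extension $E/F$ \emph{reducing} if $A_E$ contains a basic idempotent. In settings (O) and (U) this means that $A_E$ is split, and in (S) it means that $\ind(A_E)\leq 2$. Let $X$ be the Severi--Brauer variety of $A$ in (O), the variety of right ideals of reduced dimension $2$ in (S), and the Weil restriction from $Z$ to $F$ of the Severi--Brauer variety of $A$ in (U). This variety is geometrically integral, and it has an $E$-point if and only if $E$ is reducing (see \cite[\S1.C]{KMRT}). In particular, $F(X)$ is reducing. If $e\in A_E$ is a basic idempotent, then the ideals $(e+a)A_E$ with $a\in(1-e)A_Ee$ form an open subvariety of $X_E$ isomorphic to an affine space. Hence $E(X)/E$ is purely transcendental whenever $E$ is reducing.

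We now fix a basis $s_1,\dots,s_m$ of $S$ and indeterminates $t_1,\dots,t_m$, and we set
$$\hat F=F(t_1,\dots,t_m),\qquad \hat s=t_1s_1+\dots+t_ms_m\in S_{\hat F}\,.$$
Let $\Omega$ be a separable closure of $\hat F$ and let $r=n/\eps$. We show that $\hat s$ can be diagonalised over $\Omega$.

\begin{prop}\label{prop:diag}
There exist $u\in S\cap A^\times$, distinct elements $\lambda_1,\dots,\lambda_r\in\Omega$ and pairwise orthogonal basic idempotents $e_1,\dots,e_r\in A_\Omega$ such that
$$\hat s=\sum_{j=1}^r\lambda_j\,e_ju\s(e_j)$$
and such that the Galois group of $\Omega/\hat F$ permutes the pairs $(\lambda_j,e_j)$. Moreover, $e_j\in A_{\hat F(\lambda_j)}$ for all $j$, and $\hat s$ is invertible.
\end{prop}
\begin{proof}
In setting (O) we choose $u\in S\cap A^\times$ such that the involution $\theta=\Int(u)\circ\s$ is orthogonal. If $\s$ is orthogonal, then $u=1$ will do. Otherwise $\kar(F)=2$, and $u$ exists by \cite[(2.7) and (2.8)]{KMRT}. In settings (S) and (U) we have $1\in S$ by \cite[(2.6) and (2.17)]{KMRT}, and we take $u=1$ and $\theta=\s$. Since $\hat s$ specialises to $u$, it is invertible. The space $Su^{-1}$ equals $\Sym(A,\theta)$ in (O) and (U), and $\Symd(A,\theta)$ in (S).

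For $a\in Su^{-1}$, let $\chi_a$ be the reduced characteristic polynomial of $a$ in (O) and (U), and its Pfaffian characteristic polynomial in (S); see \cite[(2.9)--(2.11) and (2.16)]{KMRT}. This is a monic polynomial of degree $r$ over $F$, whose coefficients are polynomial functions of $a$. It annihilates $a$, and $\chi_a^\eps$ is the reduced characteristic polynomial of $a$.

Over an algebraic closure of $F$ there is some $a$ for which $\chi_a$ is separable. To see this, let $d$ be a diagonal $r\times r$ matrix with distinct diagonal entries. In (O) we may identify $\theta$ with transposition and take $a=d$. In (U) we take $a=(d,d)$. In (S) we identify $\theta$ with the standard symplectic involution on $2\times 2$ block matrices and take $a=\mathrm{diag}(d,d)=y+\theta(y)$, where $y=\mathrm{diag}(d,0)$.

It follows that $\chi=\chi_a$ is separable for the generic element $a=\hat su^{-1}$. Let $\lambda_1,\dots,\lambda_r\in\Omega$ be its roots, and let $e_j=p_j(a)$, where
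$$p_j(Y)=\frac{\chi(Y)}{(Y-\lambda_j)\,\chi'(\lambda_j)}\in \hat F(\lambda_j)[Y]\,.$$
The $e_j$ are pairwise orthogonal idempotents with $a=\sum_j\lambda_je_j$, and the Galois group permutes the pairs $(\lambda_j,e_j)$. Since $\lambda_j$ has multiplicity $\eps$ in the reduced characteristic polynomial of $a$, the idempotent $e_j$ is basic. From $\theta(a)=a$ we get $\theta(e_j)=e_j$, that is, $u\s(e_j)=e_ju$. Hence $e_ju\s(e_j)=e_ju$, and the formula follows from $\hat s=au$.
\end{proof}

\section{Generalised quadratic forms}

We keep the notation of Section~\ref{sec:alg}. By a \emph{generalised quadratic form} we mean a pair $\vf=(M,k)$, where $M$ is a finitely generated right $A$-module and $k\colon M\times M\to A$ is a biadditive map with $k(xa,yb)=\s(a)k(x,y)b$ for all $x,y\in M$ and $a,b\in A$. It gives rise to the hermitian form
$$h(x,y)=k(x,y)+\s(k(y,x))$$
and, for every $s\in S$, to a quadratic form $q_s$ on the $F$-vector space $M$, defined by
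$$q_s(x)=T(s\,k(x,x))\,.$$
The form $q_s$ depends linearly on $s$. Writing $b_s$ for its polar form, we have
\begin{equation}\label{eq:rules}
q_s(xa)=q_{as\s(a)}(x)\qquad\text{and}\qquad b_s(x,y)=T(s\,h(x,y))
\end{equation}
for all $x,y\in M$ and $a\in A$.

We call $x\in M$ \emph{isotropic} if $q_s(x)=0$ for all $s\in S$. In setting (O) this says that $k(x,x)\in\Alt(A,\s)$, by \cite[(2.3)]{KMRT}. So here we are dealing with the forms of Tits \cite{Tits}. In settings (S) and (U) it says that $h(x,x)=0$, because $q_{a+\s(a)}(x)=T(a\,h(x,x))$ for all $a\in A$. So here we are dealing with even hermitian forms.

A submodule is \emph{isotropic} if all its elements are. By \eqref{eq:rules}, the submodule generated by an isotropic vector is isotropic. We let $i_W(\vf)$ be the largest $F$-dimension of an isotropic submodule. We call $\vf$ \emph{anisotropic} if $i_W(\vf)=0$, and \emph{isotropic} otherwise.

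For a submodule $N\subseteq M$, consider the submodule
$$N^\perp=\{x\in M\mid h(x,y)=0\text{ for all }y\in N\}\,.$$
It is orthogonal to $N$ with respect to every $b_s$. If $s$ is invertible, then $N^\perp$ is the full orthogonal space of $N$ with respect to $b_s$, since $b_s(x,ya)=T(s\,h(x,y)a)$ for all $a\in A$. As $S$ contains an invertible element, it follows that the formation of $N^\perp$ commutes with scalar extension and that $N\subseteq N^\perp$ if $N$ is isotropic. We call $\vf$ \emph{nonsingular} if $M^\perp=0$. In that case $i_W(\vf)\leq\frac12\dim_F(M)$, and we call $\vf$ \emph{hyperbolic} if equality holds.

\begin{lemma}\label{lem:kernel}
Let $N\subseteq M$ be an isotropic submodule, let $M'$ be a submodule with $N^\perp=N\oplus M'$, and let $\vf'$ be the restriction of $\vf$ to $M'$. Let $K/F$ be a field extension.
\begin{enumerate}[$(1)$]
\item We have $i_W(\vf_K)=\dim_F(N)$ if and only if $\vf'_K$ is anisotropic.
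\item For any invertible $s\in S_K$, we have $i_W(q_s)=\dim_F(N)$ if and only if $q_s$ is anisotropic on $M'_K$.
\end{enumerate}
\end{lemma}
\begin{proof}
The hypotheses are preserved by scalar extension, so we may assume that $K=F$. For $y\in N$, $x\in M'$ and $s\in S$ we have $q_s(y+x)=q_s(x)$. Hence $(2)$ follows from Lemma~\ref{lem:enlarge}. If $x\in M'$ is nonzero and isotropic, then $N\oplus xA$ is an isotropic submodule larger than $N$. Conversely, let $N'$ be an isotropic submodule with $\dim_F(N')>\dim_F(N)$. Lemma~\ref{lem:enlarge}, applied to $q_s$ for an invertible $s\in S$, yields an element of $N'\cap N^\perp$ outside $N$. Its component in $M'$ is nonzero and isotropic.
\end{proof}

A complement $M'$ as in the lemma always exists, because $A$ is semisimple. Over a reducing field, isotropy of $\vf$ is governed by one quadratic form, as we show next.

\begin{prop}\label{prop:reduced}
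Assume that $A$ contains a basic idempotent $e$.
\begin{enumerate}[$(1)$]
\item If $\vf$ is isotropic, then $Me$ contains a nonzero isotropic vector.
\item If $K/F$ is of odd degree or purely transcendental, then $i_W(\vf_K)=i_W(\vf)$.
\end{enumerate}
\end{prop}
\begin{proof}
If $x\in M$ is nonzero and isotropic, then $xAe$ consists of isotropic vectors, and $xAe\neq 0$ since $AeA=A$. This proves $(1)$.

By Lemma~\ref{lem:basic} we have $eS\s(e)=Fs_0$ for some $s_0\in S$. For $x\in Me$ and $s\in S$ we have $q_s(x)=q_s(xe)=q_{es\s(e)}(x)$. So $x$ is isotropic if and only if $q_{s_0}(x)=0$. In view of $(1)$, the form $\vf$ is anisotropic if and only if $q_{s_0}$ is anisotropic on $Me$, and the same holds over $K$. Thus $(2)$ for anisotropic $\vf$ follows from Proposition~\ref{prop:springer}. The general case follows by applying Lemma~\ref{lem:kernel} to an isotropic submodule of maximal dimension.
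\end{proof}

The following is a version of the theorem of Bayer-Fluckiger and Lenstra \cite{BL}; compare \cite[(6.16)]{KMRT}. We add the short argument in our notation.

\begin{prop}\label{prop:BL}
Let $\vf$ be nonsingular and let $L/F$ be of odd degree. If $\vf_L$ is hyperbolic, then $\vf$ is hyperbolic.
\end{prop}
\begin{proof}
By induction on the degree we may assume that $L=F(\xi)$ and $[L:F]=2l+1>1$. Let $\mu\colon L\to F$ be the linear form with $\mu(\xi^{2l})=1$ and $\mu(\xi^j)=0$ for $0\leq j<2l$. Choose an invertible $u\in S$. Then $\mu\circ b_u$ is a nondegenerate symmetric bilinear form on the $F$-vector space $M_L$. In this proof, orthogonal spaces refer to this form and dimensions are taken over $F$.

Set $d=\dim(M)$ and $P_j=M\oplus M\xi\oplus\dots\oplus M\xi^j$. The spaces $P_{l-1}$ and $P_l$ are orthogonal and have complementary dimensions, so $P_l=P_{l-1}^\perp$. Let $J\subseteq M_L$ be an isotropic submodule of dimension $\frac12(2l+1)d$. Then $J=J^\perp$, and therefore
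$$\dim(J\cap P_l)=(2l+1)d-\dim(J+P_{l-1})=\tfrac12 d+\dim(J\cap P_{l-1})\,.$$
Hence the coefficients of $\xi^l$ of the elements of $J\cap P_l$ form a submodule $N\subseteq M$ of dimension $\frac12d$. If $x\in J\cap P_l$ has coefficient $x_l$, then $q_s(x_l)=\mu(q_s(x))=0$ for all $s\in S$. So $N$ is isotropic.
\end{proof}

\section{Algebras with quadratic pair}\label{sec:pairs}

In this section we relate quadratic pairs and involutions to generalised quadratic forms. An \emph{$F$-algebra with quadratic pair} is a triple $(A,\s,f)$ in which $\s$ is an involution of the first kind, orthogonal if $\kar(F)\neq2$ and symplectic if $\kar(F)=2$, and $f\colon\Sym(A,\s)\to F$ is a linear map with $f(a+\s(a))=\Trd_A(a)$ for all $a\in A$. If $\kar(F)\neq 2$, then $f$ is determined by $\s$.

From now on, $\cA$ denotes one of the following: an $F$-algebra with quadratic pair $(A,\s,f)$, considered in setting (O); an $F$-algebra with symplectic involution $(A,\s)$, considered in setting (S); or an $F$-algebra with unitary involution $(A,\s)$, considered in setting (U).

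We use the notions of isotropy and hyperbolicity from \cite[\S6]{KMRT}. A right ideal $I\subseteq A$ is \emph{isotropic} if $\s(I)I=0$ and, in the case of a quadratic pair, $f$ vanishes on $I\cap\Sym(A,\s)$. We call $\cA$ \emph{isotropic} if it has a nonzero isotropic right ideal, and \emph{hyperbolic} if it has one of dimension $\frac12\dim_F(A)$. The \emph{Witt index} $i(\cA)$ is the largest value of $\dim_F(I)/([Z:F]\deg(A))$ for an isotropic right ideal $I$. If $Z$ is a field, this quotient is the reduced dimension of $I$. A quadratic pair on a split algebra is the adjoint pair $\Ad(\rho)$ of a nonsingular quadratic form $\rho$, and $i(\Ad(\rho))=i_W(\rho)$; see \cite[(5.11) and (6.6)]{KMRT}.

Choose $\ell\in A$ with $\ell+\s(\ell)=1$. In the case of a quadratic pair we require that $f(s)=\Trd_A(\ell s)$ for all $s\in S$, which is possible by \cite[(5.7)]{KMRT}. We set $\vf_\cA=(A,k)$, where $k(x,y)=\s(x)\ell y$. The same element $\ell$ may be used over every extension of $F$.

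\begin{prop}\label{prop:dict}
The form $\vf_\cA$ is nonsingular, and its isotropic submodules are precisely the isotropic right ideals of $\cA$.
\end{prop}
\begin{proof}
We have $h(x,y)=\s(x)y$, so $\vf_\cA$ is nonsingular. If $I$ is an isotropic submodule, then $I\subseteq I^\perp$, which means that $\s(I)I=0$. In settings (S) and (U) the converse is clear, as there $x$ is isotropic if and only if $h(x,x)=0$.

For a quadratic pair we have $q_s(x)=\Trd_A(\ell xs\s(x))=f(xs\s(x))$. It therefore suffices to see that, for any right ideal $I$, the elements $xs\s(x)$ with $x\in I$ and $s\in S$ make up $I\cap S$. They clearly lie in $I\cap S$. Write $I=eA$ with an idempotent $e$. Any $s\in I\cap S$ satisfies $s=es$, hence $s=s\s(e)$, and so $s=es\s(e)$.
\end{proof}

\section{The generic trace form}

We now come to our main results. Let $\vf=(M,k)$ be a generalised quadratic form in any of the three settings. We define the \emph{generic trace form} of $\vf$ to be the quadratic form
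$$\tau_\vf=q_{\hat s}=t_1q_{s_1}+\dots+t_mq_{s_m}$$
on the $\hat F$-vector space $M_{\hat F}$.

\begin{thm}\label{thm:aniso}
The following are equivalent:
\begin{enumerate}[$(i)$]
\item $\vf_L$ is anisotropic for every odd degree extension $L/F$.
\item $\tau_\vf$ is anisotropic.
\item $\vf_E$ is anisotropic for some reducing extension $E/F$.
\item $\vf_{F(X)}$ is anisotropic.
\end{enumerate}
\end{thm}
\begin{proof}
$(i)\Rightarrow(ii)$: A common zero of $q_{s_1},\dots,q_{s_m}$ over $L$ is a nonzero isotropic vector of $\vf_L$. So this follows from Proposition~\ref{prop:CTL}.

$(ii)\Rightarrow(iii)$: Assume that $\vf$ is isotropic over every reducing extension of $F$. Let $u$, $\lambda_j$ and $e_j$ be as in Proposition~\ref{prop:diag}. By \eqref{eq:rules} we have
\begin{equation}\label{eq:transfer}
\tau_\vf(x)=\sum_{j=1}^r\lambda_j\,q_u(xe_j)\qquad\text{for all }x\in M_\Omega\,.
\end{equation}
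The field $K=\hat F(\lambda_1)$ is reducing, because $e_1\in A_K$. Hence $\vf_K$ is isotropic, and by Proposition~\ref{prop:reduced} there is a nonzero isotropic vector $y\in M_Ke_1$.

Number the $\lambda_j$ so that $\lambda_1,\dots,\lambda_d$ are the conjugates of $\lambda_1$ over $\hat F$. For $j\leq d$, let $y_j\in M_\Omega$ be the image of $y$ under the $\hat F$-embedding $K\to\Omega$ that sends $\lambda_1$ to $\lambda_j$. Then $y_j$ is isotropic and $y_j=y_je_j$. The vector
$$x=y_1+\dots+y_d$$
is invariant under the Galois group of $\Omega/\hat F$, so it lies in $M_{\hat F}$. As the $e_j$ are pairwise orthogonal, we have $xe_j=y_j$ for $j\leq d$ and $xe_j=0$ for $j>d$. Hence $x\neq 0$, and $\tau_\vf(x)=0$ by \eqref{eq:transfer}.

$(iii)\Rightarrow(iv)$: The extension $E(X)/E$ is purely transcendental. By Proposition~\ref{prop:reduced}, $\vf$ is anisotropic over $E(X)$, and hence over its subfield $F(X)$.

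$(iv)\Rightarrow(i)$: The field $F(X)$ is reducing and $L(X)/F(X)$ is of odd degree. By Proposition~\ref{prop:reduced}, $\vf$ is anisotropic over $L(X)$, and hence over $L$.
\end{proof}

\begin{thm}\label{thm:witt}
With $L$ running over the odd degree extensions of $F$ and $E$ over the reducing extensions of $F$, we have
$$\max_L\, i_W(\vf_L)\;=\;i_W(\tau_\vf)\;=\;i_W(\vf_{F(X)})\;=\;\min_E\, i_W(\vf_E)\,.$$
\end{thm}
\begin{proof}
Choose $L$ for which the maximum $w$ is attained, and an isotropic submodule $N\subseteq M_L$ with $\dim_L(N)=w$. Let $\vf'$ be the restriction of $\vf_L$ to a complement of $N$ in $N^\perp$. By the maximality of $w$ and Lemma~\ref{lem:kernel}, the form $\vf'$ is anisotropic over every odd degree extension of $L$. By Theorem~\ref{thm:aniso}, applied over $L$, both $\tau_{\vf'}$ and $\vf'_{L(X)}$ are anisotropic. Since $\hat s$ is invertible, Lemma~\ref{lem:kernel} gives
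$$i_W\bigl((\tau_\vf)_{L(t_1,\dots,t_m)}\bigr)=w=i_W(\vf_{L(X)})\,.$$
The extensions $L(t_1,\dots,t_m)/\hat F$ and $L(X)/F(X)$ are of odd degree. Hence $i_W(\tau_\vf)=w=i_W(\vf_{F(X)})$ by Propositions~\ref{prop:springer} and~\ref{prop:reduced}. Finally, $F(X)$ is reducing, and for any reducing $E$ we have $i_W(\vf_{F(X)})\leq i_W(\vf_{E(X)})=i_W(\vf_E)$ by Proposition~\ref{prop:reduced}.
\end{proof}

\begin{thm}\label{thm:hyp}
Let $\vf$ be nonsingular. Then $\vf$ is hyperbolic if and only if $\vf_{F(X)}$ is hyperbolic, and this holds if and only if $\tau_\vf$ is hyperbolic.
\end{thm}
\begin{proof}
The form $\tau_\vf$ is nonsingular, as $\hat s$ is invertible. By Theorem~\ref{thm:witt}, each of $\vf_{F(X)}$ and $\tau_\vf$ is hyperbolic if and only if $\vf$ is hyperbolic over some odd degree extension of $F$. Now apply Proposition~\ref{prop:BL}.
\end{proof}

\begin{cor}\label{cor:main}
Let $\cA$ be an algebra with quadratic pair, with symplectic involution or with unitary involution over an arbitrary field $F$. Let $\tau$ be the generic trace form of $\vf_\cA$. Then
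$$\max_{[L:F]\text{ odd}}i(\cA_L)\;=\;i(\cA_{F(X)})\;=\;\frac{i_W(\tau)}{[Z:F]\deg(A)}\,.$$
In particular, $\cA_{F(X)}$ is isotropic if and only if $\cA$ is isotropic over an odd degree extension of $F$. Moreover, $\cA_{F(X)}$ is hyperbolic if and only if $\cA$ is hyperbolic.
\end{cor}
\begin{proof}
Combine Proposition~\ref{prop:dict} with Theorems~\ref{thm:witt} and~\ref{thm:hyp}.
\end{proof}

For quadratic pairs, the first statement in the next corollary is the theorem of \cite{Kpair}. The second extends \cite[Thm.~1.2]{Khyp} to all characteristics.

\begin{cor}
Assume that $Z$ is a field and that $\ind(A)$ is a power of $2$, which is always the case if $Z=F$. Then $\ind(A)$ divides $i(\cA_{F(X)})$. If $\cA$ is anisotropic and $\deg(A)\leq 2\ind(A)$, then $\cA_{F(X)}$ is anisotropic.
\end{cor}
\begin{proof}
Choose $L/F$ of odd degree with $i(\cA_L)=i(\cA_{F(X)})$. We have $\ind(A_L)=\ind(A)$, and this number divides the reduced dimension of every right ideal of $A_L$. This proves the first statement. If $\deg(A)\leq 2\ind(A)$ and $i(\cA_{F(X)})>0$, then $\cA_{F(X)}$ is therefore hyperbolic, and so is $\cA$.
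\end{proof}

The following example shows that the generic element $\hat s$ cannot be replaced by elements of $S$.

\begin{ex}
Let $A$ be the algebra of Hamilton quaternions over $F=\mathbb{R}$, with standard generators $\mathbf{i}$ and $\mathbf{j}$. Let $\cA$ be given by the orthogonal involution $\s$ with $\s(\mathbf{i})=-\mathbf{i}$ and $\s(\mathbf{j})=\mathbf{j}$. Then $q_s(x)=\frac12\Trd_A(s\,\s(x)x)$, and $q_s(\mathbf{j}x)=-q_s(x)$ because $\s(\mathbf{j})\mathbf{j}=-1$. So for every nonzero $s\in S$ the real form $q_s$ is nonsingular of signature $0$, and hence hyperbolic. On the other hand, $A$ is a division algebra and $\mathbb{R}$ has no proper extension of odd degree. Thus the generic trace form is anisotropic by Theorem~\ref{thm:aniso}.
\end{ex}

\section{Totally decomposable quadratic pairs}

An algebra with involution is \emph{totally decomposable} if it is a tensor product, over its centre, of quaternion algebras with involution. Following \cite[\S6]{BD}, an algebra with quadratic pair is \emph{totally decomposable} if it is the tensor product of a totally decomposable algebra with involution and a quaternion algebra with quadratic pair. These properties are preserved by scalar extension. We use the following known facts, all valid in arbitrary characteristic.
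\begin{enumerate}[$(a)$]
\item A nonsingular quadratic form of dimension $2^d$, where $d\geq 1$, is similar to a Pfister form if and only if it is anisotropic or hyperbolic over every field extension \cite[(9.10) and (23.4)]{EKM}.
\item A totally decomposable quadratic pair on a split algebra is adjoint to a Pfister form; see \cite[Thm.~1]{Becher} and \cite[(7.3)]{BD}.
\item A totally decomposable symplectic involution on an algebra of index at most two is anisotropic or hyperbolic, and so is a totally decomposable unitary involution on a split algebra \cite[\S6]{Dolphin}.
\end{enumerate}
We can now remove the restrictions on the index.

\begin{thm}\label{thm:totdec}
Let $\cA$ be a totally decomposable $F$-algebra with quadratic pair, with symplectic involution or with unitary involution. Then $\cA$ is anisotropic or hyperbolic over every field extension of $F$. If $\cA$ is anisotropic, then it stays anisotropic over $F(X)$ and over every odd degree extension of $F$.
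\end{thm}
\begin{proof}
As $F(X)$ is reducing, $\cA_{F(X)}$ is anisotropic or hyperbolic by $(a)$, $(b)$ and $(c)$. In the first case, $\cA$ is anisotropic over $F$ and over every odd degree extension of $F$ by Corollary~\ref{cor:main}. In the second case, $\cA$ is hyperbolic by the same corollary. This argument applies equally to $\cA_K$ for any field extension $K/F$.
\end{proof}

Finally, we show that two of the possible notions of a Pfister involution considered in \cite{BPQ} agree for quadratic pairs over any field. In characteristic different from two, this is a consequence of \cite{Khyp}.

\begin{thm}
Let $\cA$ be an $F$-algebra with quadratic pair of degree $2^d$, where $d\geq 1$. The following are equivalent:
\begin{enumerate}[$(i)$]
\item For every field extension $K/F$, the pair $\cA_K$ is anisotropic or hyperbolic.
\item For every splitting field $E$ of $A$, the pair $\cA_E$ is adjoint to a Pfister form.
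\item The pair $\cA_{F(X)}$ is adjoint to a Pfister form.
\end{enumerate}
\end{thm}
\begin{proof}
Similar forms have isomorphic adjoint pairs, so $(i)$ implies $(ii)$ by $(a)$. Clearly $(ii)$ implies $(iii)$. Assume $(iii)$, and let $K/F$ be an extension such that $\cA_K$ is isotropic. As $K(X)$ contains both $K$ and $F(X)$, the pair $\cA_{K(X)}$ is adjoint to an isotropic Pfister form. It is therefore hyperbolic. By Corollary~\ref{cor:main}, applied over $K$, the pair $\cA_K$ is hyperbolic.
\end{proof}

\end{document}
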